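\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Up}{Up}

\begin{document}
\title{An Unconditional Square-Root Barrier\\ for Matching and Independent Set in MPC}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an unconditional lower bound for massively parallel computation (MPC) of a maximal independent set, a maximal matching, or a constant approximation of maximum matching or minimum vertex cover. On $n$-vertex graphs of maximum degree $\Delta$, with local memory $S\ge\Delta$, each of these problems needs
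\[
\Omega\Bigl(\min\Bigl\{\frac{\log\Delta}{\sqrt{\log S\cdot\log\log\Delta}},\ \sqrt{\frac{\log n}{\log S}}\Bigr\}\Bigr)
\]
rounds. The bound covers all randomized algorithms, with any number of machines, and assumes neither a conjecture nor component stability. For $S=\poly(\Delta)$ and $n\ge 2^{\log^2\Delta}$ it is $\Omega(\sqrt{\log\Delta/\log\log\Delta})$. Hence, as a function of $\Delta$ and $S$, the square-root speed-up of Ghaffari and Uitto [SODA'19] is essentially the best possible. The bound is super-constant only for $S=n^{o(1)}$. For $S=n^{\Omega(1)}$, any super-constant bound would separate $\mathsf{NC}^1$ from $\mathsf{P}$.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}
We show that the square-root speed-up that MPC offers for independent set, matching and vertex cover cannot be improved, beyond doubly logarithmic factors, as a function of the maximum degree and the local memory. After fixing the model and recalling what is known, we give the precise bounds and say which range of memory they leave open.

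\subsection{Models and Basic Definitions}\label{sec:model}
\paragraph{Massively Parallel Computation.} In the MPC model \cite{KSV,GSZ,BKS}, the edges of a graph with vertex set $[n]$ are spread arbitrarily over machines that hold $S$ words each. In one round, every machine computes without restriction and then sends and receives at most $S$ words. The machines know $n$ and upper bounds on the maximum degree and the number of edges. As usual, $S$ is at least a large constant times $\log n$, the global memory exceeds the input size by a large constant factor, and a randomized algorithm must respect the memory limit with probability $1-1/n$ on each input. The regime $S=n^\delta$ with constant $\delta\in(0,1)$ is called \emph{scalable}.

\paragraph{Algorithms with Limited Fan-in.} Our proofs use only the bound on the \emph{number} of messages. We therefore work in a stronger model.

\begin{definition}[$S$-Limited Algorithm]
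The vertices are partitioned among finitely many machines, with at most $S$ per machine. The machine that holds $v$ is the \emph{home} of $v$ and starts with the adjacency list of $v$. All machines share a random seed. In each round, every machine sends at most $S$ messages of arbitrary length, whose contents and recipients are functions of its state. Its next state is an arbitrary function of its current state and the messages it receives.

A run \emph{overflows} if some machine receives more than $S$ messages in one round; the run remains well defined in that case. We require that, on each graph of maximum degree at most $\Delta$, the run overflows with probability at most $n^{-1/2}$.

At the end, the home of $v$ says whether $v$ is in the output set. For matching problems it names at most one neighbor of $v$, and the output consists of the pairs that name each other.
\end{definition}

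For $S\ge\Delta$, an MPC algorithm becomes $S$-limited at the cost of two rounds. Add a separate home for every vertex. In a first round, send each edge from the home of its smaller endpoint to a random original machine. With probability $1-1/n$, this is a legal initial placement. In a last round, send each output vertex or edge to the relevant homes.

\paragraph{LOCAL Model and Problems.} In the LOCAL model, each vertex is a processor that exchanges unbounded messages with its neighbors in every round. We write MIS for maximal independent set. A matching or vertex cover is \emph{$A$-approximate} if its size is within a factor $A$ of the optimum. Logarithms are to base $2$ unless a base is shown.

\subsection{State of the Art in MPC Algorithms and Lower Bounds}
\paragraph{The Square-Root Barrier.} Apart from $\poly(\log\log n)$ terms, all four problems have randomized LOCAL algorithms with $O(\log\Delta)$ rounds. Ghaffari and Uitto \cite{GU}, and Onak \cite{Onak} for the approximation problems, showed that $k$ such rounds can be simulated on a sampled subgraph whose $k$-hop neighborhoods have size about $2^{k^2}$. These neighborhoods can be collected in $O(\log k)$ MPC rounds by graph exponentiation. With $k\approx\sqrt{\log\Delta}$, this gives $\widetilde O(\sqrt{\log\Delta})$ rounds from neighborhoods of size $\poly(\Delta)$. Whether this can be improved to $\poly(\log\log n)$ is a central question of the area.

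\paragraph{Breaking the Barrier for Orientation.} Low out-degree orientation was stuck at the same square root until Ghaffari and Grunau \cite{GG} gave a $\poly(\log\log n)$-round scalable algorithm. They keep a tree-shaped view at each vertex and prune it during exponentiation. For a polylogarithmic threshold, $k$ steps of peeling are then simulated for most vertices with views of size $(\log n)^{O(k)}$. Their paper points to MIS and matching as the main problems that remain at the barrier. Mitrovi\'c, Pan and Sheu \cite{MPS} extend the method to other peeling processes with a fixed threshold. They ask for comparable progress when the threshold changes between steps, as it does for matching.

\paragraph{Lower Bounds.} Kuhn, Moscibroda and Wattenhofer \cite{KMW} proved that the four problems need $\Omega(\min\{\log\Delta/\log\log\Delta,\sqrt{\log n/\log\log n}\})$ LOCAL rounds. Three kinds of results bear on MPC.
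\begin{itemize}
\item LOCAL bounds lift to $\Omega(\log\log n)$ rounds in scalable MPC \cite{GKU,CDP}. These liftings lose an exponential, assume the 1-vs-2-cycle conjecture, and apply to component-stable algorithms.
\item Roughgarden, Vassilvitskii and Wang \cite{RVW} show that a function of polynomial degree $D$ needs $\Omega(\log_S D)$ rounds. This is unconditional, but gives nothing here once $S\ge\Delta$, because one output bit of an MIS can be computed with $\poly(\Delta)\log n$ adaptive queries \cite{Gha}. They also show that a bound of $\omega(\log_S n)$ for a problem in $\mathsf P$, with polynomially many machines, would imply $\mathsf{NC}^1\ne\mathsf P$.
\item Azarmehr, Behnezhad, Ghafari and Sudan \cite{ABGS} prove that \emph{non-adaptive} local computation algorithms need $\Delta^{\Omega(\log\Delta/\log\log\Delta)}$ queries for these problems. This is the closest earlier result. It shows that the $2^{k^2}$-size neighborhoods cannot be shrunk much if they are chosen in advance. It does not constrain an algorithm that prunes its views adaptively, aggregates information, or communicates in some other way.
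\end{itemize}
To our knowledge, no unconditional super-constant MPC lower bound was known for any of the four problems when $S\ge\Delta$.

\subsection{Our Results}
Our first theorem concerns approximation.

\begin{theorem}\label{thm:approx}
Let $S\ge\Delta\ge4$ and $A\ge2$. Consider a randomized MPC algorithm with local memory $S$ and any number of machines. Suppose that, on every $n$-vertex graph of maximum degree at most $\Delta$, it computes an $A$-approximate maximum matching with probability at least $2/3$. Then its number of rounds is at least
\[
\Omega\Bigl(\min\Bigl\{\frac{\log\Delta}{\sqrt{\log S\cdot\log(A\log\Delta)}},\ \sqrt{\frac{\log n}{\log S}}\Bigr\}\Bigr)-O(1).
\]
The same holds for $A$-approximate minimum vertex cover. The hidden constants are absolute.
\end{theorem}

The symmetry-breaking problems inherit the bound.

\begin{theorem}\label{thm:mis}
In the same setting, computing a maximal matching or an MIS with probability at least $2/3$ takes
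\[
\Omega\Bigl(\min\Bigl\{\frac{\log\Delta}{\sqrt{\log S\cdot\log\log\Delta}},\ \sqrt{\frac{\log n}{\log S}}\Bigr\}\Bigr)-O(1)
\]
rounds.
\end{theorem}

For vertex cover with $A\ge\log^3 n$, the first term of Theorem~\ref{thm:approx} is tight in $\Delta$, $S$ and $A$ simultaneously, up to a factor $O(\log\log S)$. Section~\ref{sec:upper} verifies this with the method of \cite{GU,Onak}.

\paragraph{Discussion.} The theorems have three consequences.
\begin{enumerate}
\item Take $n=2^{\lceil\log^2\Delta\rceil}$. With memory $\poly(\Delta,\log n)$, no algorithm runs in $o(\sqrt{\log\Delta/\log\log\Delta})+\poly(\log\log n)$ rounds. Even with memory $2^{\log^{2-\eps}\Delta}$, for a constant $\eps>0$, one needs $\log^{\Omega(1)}\Delta$ rounds. So no pruning rule can compress the $O(\log\Delta)$ steps of a matching algorithm in the way that \cite{GG} compresses fixed-threshold peeling.
\item For a constant $\eps\in(0,1/2)$ and $S=2^{\log^{1-\eps}n}$, the four problems need $\Omega(\log^{\eps/2}n)$ rounds, even when every adjacency list fits in one machine.
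\item In the adaptive MPC model \cite{AMPC}, memory $\poly(\Delta)\log n$ and enough machines suffice to compute an MIS in $O(1)$ rounds, by running the query algorithm of \cite{Gha}. So MIS separates the two models unconditionally.
\end{enumerate}
We do \emph{not} settle the scalable regime. For $S=n^\delta$ our bound is only $\Omega(1/\sqrt\delta)$, and an algorithm with $\log_S n\cdot\poly(\log\log n)$ rounds is not excluded. By \cite{RVW}, excluding it unconditionally would require a new circuit lower bound. Our theorems say that such an algorithm must use the fact that the whole graph is not much larger than one machine.

\subsection{Technical Overview}
\paragraph{The Hard Graphs.} Most vertices are \emph{free}. The others are \emph{hubs} of types $1,\dots,L$, where $L\approx\log\Delta/\log B$ and $B=\poly(\log\Delta)$. A free vertex has about $B$ times as many neighbors of type $a$ as of type $a+1$. A hub of type $a$ looks like a free vertex, except that its edges to type $a-1$ are replaced by edges to later types. This is the degree-padding idea of \cite{KMW,KMNT}, in a random form related to the instances of \cite{BRR,ABGS}. A good matching or cover must treat hubs of type $L$ differently from free vertices.

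Suppose the types up to $\ell$ are known. Evidence that a vertex has type $\ell+k$ lies at the far end of paths that descend one type per step. Among the paths that avoid the known types, these form a fraction of about $B^{-k}B^{-(k-1)}\cdots B^{-1}=B^{-\Theta(k^2)}$. This rarity also underlies \cite{ABGS}. It suggests that a round gains only $k\approx\sqrt{\log_B S}$ types.

\paragraph{From Rare Paths to Arbitrary Algorithms.} Two things stand in the way of a proof. After $i$ rounds a machine depends on up to $S^i$ parts of the input, which is soon enough to include many rare paths. A machine also learns from the messages that it does \emph{not} receive.

We handle both by simplifying the input after every round. This follows the restriction method for parallel machines \cite{BH}, with random projections \cite{HRST} in place of restrictions. We fix everything except the types in a tree around one edge, so that the input becomes a function of \emph{probes} such as ``does $w$ have type $\ell$?''. We maintain that each machine depends on at most $S^4$ probes.

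The main step reveals enough randomness to make each probe for type $\ell$ a function of a single probe for type $\ell+k$. This function is constant unless a rare path leads to the old probe, and different new probes require \emph{disjoint} rare paths. Hence, with high probability, all machines are left with only $O(L)$ probes each. At that point, few machines can ever write to a given recipient, since otherwise some input would overflow it. So one more round brings the dependence back to at most $S^4$ probes. After $L/k-1$ rounds, a given machine is still unlikely to depend on the types of the two endpoints.

\subsection{Other Related Work}
\paragraph{Dependence on $n$ in LOCAL.} Khoury and Schild \cite{KS} recently proved that MIS needs $\Omega(\log n/\log\log n)$ LOCAL rounds. For approximate matching and vertex cover, the best lower bound remains that of \cite{KMW}, while Davies-Peck \cite{DP} gives an upper bound of $O(\log n/\log^2\log n)$. The square root in our second term has the same origin as the one in \cite{KMW}: a tree of depth $L$ and degree $\Delta$ must fit in the graph.

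\paragraph{Other Unconditional Bounds.} Beame, Koutris and Suciu \cite{BKS} prove multi-round lower bounds for algorithms with restricted messages. Charikar, Ma and Tan \cite{CMT} extend the polynomial method to adaptive MPC.

\section{Preliminaries}
Fix integers $L\ge3$ and $B\ge1000L$, and a bit $\theta\in\{0,1\}$. Put
\[
d=B^{L+2},\qquad M=d^L,\qquad N=d^{6L}.
\]
The hard graphs have $N$ vertices and, with high probability, maximum degree at most $d$. Since $L\le\log d/11$, we have $2^{-d/3}\le N^{-4}$. We use the following Chernoff bound: a binomial or Poisson variable with mean at most $t/6$ is at least $t$ with probability at most $2^{-t}$.

\subsection{The Hard Distribution}
The \emph{types} are $1,\dots,L$ and $\infty$. Vertices of type $\infty$ are \emph{free} and the others are \emph{hubs}. We treat $\infty$ as larger than every integer, with $\infty-2=\infty$. Let $\pi(a)=1/B$ for $1\le a\le L$, and let $\pi(\infty)=1-L/B\ge0.999$. For $0\le a\le L$, let
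\[
\Up(a)=\{b: a+2\le b\le L\}\cup\{\infty\},
\]
and let $\nu_a$ be $\pi$ conditioned on $\Up(a)$. Set $D_{L+1}=\theta$ and $D_L=B$. For $a=L,\dots,1$, define
\[
w_a=B\,(D_a-D_{a+1}),\qquad D_{a-1}=\pi(\Up(a))\,w_a .
\]
Define a symmetric function $W$ on pairs of types as follows. For $1\le a\le L$ and $b\in\Up(a)$, let $W(a,b)=W(b,a)=w_a$. Let $W(\infty,\infty)=\theta/\pi(\infty)$. All other values are $0$.

\begin{claim}\label{cl:growth}
For $1\le a\le L$ we have $D_{a-1}\ge\sqrt B\,D_a$. Moreover, $D_0$ and all values of $W$ are at most $d/B$.
\end{claim}
\begin{proof}
Suppose $D_{a+1}\le D_a/2$, which holds for $a=L$. Then $BD_a/4\le D_{a-1}\le w_a\le BD_a$. In particular $D_a\le D_{a-1}/2$, so these inequalities hold for all $a$ by induction. The first assertion follows from $B/4\ge\sqrt B$. The second follows from $D_0\le w_1$, $w_a\le B^{L+1}$ and $W(\infty,\infty)\le2$.
\end{proof}

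\begin{definition}[The Random Graph]
In the random graph $\cG$ on $[N]$, each vertex $x$ draws a type $\tau(x)$ from $\pi$ independently. Each pair $\{x,x'\}$ is then an edge independently with probability $W(\tau(x),\tau(x'))/N$. For distinct vertices $u,v$, the graph $\cG_{uv}(a,b)$ is drawn in the same way, except that $\tau(u)=a$, $\tau(v)=b$, and the edge $\{u,v\}$ is present. Algorithms see the graph but not the types.
\end{definition}

If $W(a,b)>0$, then $\cG_{uv}(a,b)$ is $\cG$ conditioned on these three facts. By the Chernoff bound, $\cG$ has a vertex of degree above $d$ with probability at most $N^{-3}$.

Let $\lambda(a,b)=W(a,b)\pi(b)$ and $\Lambda(a)=\sum_b\lambda(a,b)$. The definitions give
\begin{equation}\label{eq:lambda}
\lambda(a,b)=\begin{cases}
D_b-D_{b+1} & \text{if } b\le L \text{ and } b\le a-2,\\
D_{a-1}\,\nu_a(b) & \text{if } a\le L \text{ and } b\in\Up(a),\\
\theta & \text{if } a=b=\infty,\\
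0 & \text{otherwise.}
\end{cases}
\end{equation}

\subsection{The Neighborhood of an Edge}
Fix $u\neq v$ and types $a,b\in\{L,\infty\}$. We now generate a close approximation of $\cG_{uv}(a,b)$ from randomness that does not depend on $a$ and $b$. An auxiliary type $0$ means ``not in the tree''. Throughout, a node counts as one of its own ancestors.

\begin{definition}[Planted Experiment]\label{def:planted}\leavevmode
\begin{enumerate}
\item \textbf{Host.} Grow two trees from the roots $u$ and $v$. Each node of depth less than $L$ has an independent $\mathrm{Poisson}(D_0)$ number of children.
\item \textbf{Background.} Draw a type $\tau_0(x)$ from $\pi$ for each $x\in[N]$, and a uniform number $X_{xx'}\in[0,1]$ for each unordered pair.
\item \textbf{Names.} The experiment \emph{fails} if some host node has more than $d/3$ children, or if some $x$ has $X_{xx'}\le d/(BN)$ for more than $d/3$ vertices $x'$. Otherwise the host has at most $M$ nodes. Identify its non-root nodes with distinct uniformly random vertices of $[N]\setminus\{u,v\}$.
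\item \textbf{Marks.} Each non-root node $w$ draws a \emph{level} $\xi_w\in\{0,\dots,L,\infty\}$, with $\Pr[\xi_w\ge i]=D_i/D_0$ for $0\le i\le L+1$. It also draws $\eta_w(s)$ from $\nu_s$ for each $0\le s\le L$. All these draws are independent.
\item \textbf{Types.} Set $\sigma(u)=a$ and $\sigma(v)=b$. If the parent of $w$ has type $s$, set
\begin{equation}\label{eq:rule}
\sigma(w)=\begin{cases}\xi_w & \text{if } \xi_w\le s-2,\\ \eta_w(s) & \text{otherwise.}\end{cases}
\end{equation}
\item \textbf{Graph.} Let $F$ be the forest of host nodes that have no non-root ancestor of type $0$. Let $F^\circ$ be the set of its nodes of depth less than $L$. Put $\tau=\sigma$ on $F$ and $\tau=\tau_0$ elsewhere. The graph consists of the edge $\{u,v\}$, the edges of $F$, and all pairs $x,x'\notin F^\circ$ with $X_{xx'}\le W(\tau(x),\tau(x'))/N$.
\end{enumerate}
\end{definition}

For $s=\infty$ the first case of \eqref{eq:rule} always applies. In all cases,
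\begin{equation}\label{eq:min}
\sigma(w)\ge\min\{\xi_w,s\}.
\end{equation}
The next lemma is a version of the standard tree approximation for block models (cf.\ \cite{MNS}).

\begin{lemma}\label{lem:tv}
The outcome of the planted experiment, with failure counted as a separate outcome, is within total variation distance $1/d$ of $\cG_{uv}(a,b)$.
\end{lemma}
\begin{proof}
The host has at most $M$ nodes in expectation. By Claim~\ref{cl:growth} and the Chernoff bound, the experiment fails with probability at most $(M+N)2^{-d/3}\le N^{-2}$.

Call an outcome $(\tau,G)$ of a non-failing experiment \emph{typical} if, for every type $s$,
\[
\frac1N\sum_{x\in[N]}W(s,\tau(x))\le\Lambda(s)+2d^{-2L}.
\]
With $\tau_0$ in place of $\tau$, the left side has mean $\Lambda(s)$ and variance at most $d^2/N$. Passing from $\tau_0$ to $\tau$ changes it by at most $Md/N\le d^{-2L}$. By Chebyshev's inequality, atypical outcomes have total probability at most $(L+1)d^{2-2L}\le d^{-3}$.

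Fix a typical outcome. It determines $F$, as the ball of radius $L$ around $\{u,v\}$ with the edges that touch $F^\circ$. Let $F$ have $f$ non-root nodes, and write $p(x)$ for the parent of $x$. Compare \eqref{eq:rule} with \eqref{eq:lambda}. By Poisson thinning, a node of $F^\circ$ of type $s$ has independent $\mathrm{Poisson}(\lambda(s,s'))$ numbers of children of each type $s'\ne0$. So the planted probability of the outcome is at most
\[
\frac{\Gamma}{(N-2)(N-3)\cdots(N-1-f)}\ \prod_{x\in F^\circ}e^{-\Lambda(\tau(x))}\prod_{x\in F\setminus\{u,v\}}\lambda(\tau(p(x)),\tau(x)).
\]
Here $\Gamma$ is the product of $\pi(\tau(x))$ over $x\notin F$ and of the edge and non-edge probabilities of the pairs outside $F^\circ$. In $\cG_{uv}(a,b)$, the same outcome has probability at least
\[
\frac{\Gamma}{N^f}\ \prod_{x\in F^\circ}\prod_{x'\in[N]}\Bigl(1-\frac{W(\tau(x),\tau(x'))}{N}\Bigr)\prod_{x\in F\setminus\{u,v\}}\lambda(\tau(p(x)),\tau(x)),
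\]
because the double product contains a factor for each non-edge that touches $F^\circ$. Use $1-z\ge e^{-z-z^2}$ for $z\in[0,1/2]$, together with typicality. The second expression is then at least
\[
(1-M/N)^M\exp\bigl(-M(2d^{-2L}+d^2/N)\bigr)\ge1-4d^{-L}
\]
times the first. Hence the distance is at most $N^{-2}+d^{-3}+4d^{-L}\le1/d$.
\end{proof}

\section{Indistinguishability in MPC}
In this section we show that a fast algorithm cannot tell whether the endpoints of an edge have type $L$ or are free. Fix an $S$-limited algorithm for $N$-vertex graphs of maximum degree at most $d$, where $S\ge d$. Put
\[
k=1+\bigl\lceil6\sqrt{\log_B S}\,\bigr\rceil\le8\sqrt{\log_B S},\qquad K=S^4,\qquad r=3L,\qquad q=L+2.
\]
Since $q^r\le B^{3L}=d^3/B^6$, we have
\begin{equation}\label{eq:params}
B^{-k(k-1)/4}\le S^{-9}\qquad\text{and}\qquad r\,(1+2Sq^r)\le K .
\end{equation}
All definitions below refer to a planted experiment that has not failed.

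\subsection{Probes}
\begin{definition}[Probes and Answer Vectors]
For $0\le\ell\le L$, let $T_\ell$ be the set of host nodes of depth at most $L-\ell$ all of whose non-root ancestors have level at least $\ell$. Each $w\in T_\ell$ carries one \emph{$\ell$-probe}.
\begin{itemize}
\item If $w$ has depth less than $L-\ell$, the probe asks whether $\sigma(w)=\ell$. Its possible answers are yes and no.
\item If $w$ has depth $L-\ell$, the probe asks for $\sigma(w)$. Its possible answers are $\ell,\dots,L,\infty$.
\end{itemize}
An \emph{$\ell$-vector} is an arbitrary choice of one possible answer for each $\ell$-probe. The \emph{true} $\ell$-vector consists of the correct answers.
\end{definition}

By \eqref{eq:min}, all nodes of $T_\ell$ have type at least $\ell$, so the true vector is an $\ell$-vector. Each probe has at most $q$ possible answers. We stress that an $\ell$-vector need not be consistent with any choice of marks.

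Step 6 of Definition~\ref{def:planted} needs only the answers to the $0$-probes in order to build the graph. It therefore defines a graph $G(y)$ for \emph{every} $0$-vector $y$.

\begin{claim}\label{cl:input}
Every graph $G(y)$ has maximum degree at most $d$. Each adjacency list depends on at most $(d+1)(L+1)$ coordinates of $y$, and at most $(d+1)M$ lists depend on $y$ at all.
\end{claim}
\begin{proof}
Call a pair $\{x,x'\}$ \emph{potential} if it is $\{u,v\}$, is a host edge, or has $X_{xx'}\le d/(BN)$. Every edge of $G(y)$ is a potential pair, and each vertex is in at most $2d/3+1\le d$ potential pairs. Whether a potential pair is an edge depends only on the answers at the host ancestors of its two vertices. A vertex has at most $L+1$ such ancestors, and has none if it is outside the host.
\end{proof}

Let $\cI_\ell$ denote the following information: the seed of the algorithm, the host with its names, the background, the set $T_\ell$, and the marks of all nodes outside $T_\ell$. It does not involve the root types $a,b$. For $\ell'\ge\ell$, the information $\cI_{\ell'}$ determines $\cI_\ell$. About the marks inside $T_\ell$, the information $\cI_\ell$ says only that the levels are at least $\ell$. So, conditioned on $\cI_\ell$, the levels of the non-root nodes $w\in T_\ell$ are independent, and by Claim~\ref{cl:growth},
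\begin{equation}\label{eq:cond}
\Pr[\xi_w\ge\ell+i\mid\cI_\ell]=D_{\ell+i}/D_\ell\le B^{-i/2}\qquad\text{for }0\le i\le L-\ell .
\end{equation}

\subsection{Project}
Fix $\ell\geq 0$ with $\ell'=\ell+k\le L$. We express the $\ell$-probes in terms of the $\ell'$-probes. For $w\in T_\ell\setminus T_{\ell'}$, the \emph{anchor} of $w$ is its nearest ancestor in $T_{\ell'}$. It exists because the roots belong to $T_{\ell'}$.

\begin{definition}[Projection]
Given $\cI_{\ell'}$, we map each $\ell'$-vector $y$ to an $\ell$-vector $\Phi_\ell(y)$. At a node $w\in T_{\ell'}$ the answer is no. For $w\in T_\ell\setminus T_{\ell'}$ with anchor $z$, proceed as follows.
\begin{enumerate}
\item Give $z$ the type $\ell'$ if $y_z$ is yes, the type $\infty$ if $y_z$ is no, and the type $y_z$ if $y_z$ is a type.
\item Apply \eqref{eq:rule} along the path from $z$ down to $w$. The marks needed for this are part of $\cI_{\ell'}$.
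\item Answer the $\ell$-probe at $w$ according to the resulting type, which is at least $\ell$ by \eqref{eq:min}.
\end{enumerate}
The node $w$ is \emph{live} if its answer is not the same for all $y$.
\end{definition}

\begin{claim}\label{cl:true}
The projection $\Phi_\ell$ maps the true $\ell'$-vector to the true $\ell$-vector.
\end{claim}
\begin{proof}
A node of $T_{\ell'}$ has depth less than $L-\ell$ and type at least $\ell'>\ell$, so the answer no is correct. For any other node $w$, the anchor $z$ is given its true type, except possibly when $y_z$ is no. In that case $\sigma(z)\ge\ell'+1$, and $z$ has depth less than $L-\ell'$. Let $x$ be the child of $z$ on the path to $w$. It has depth at most $L-\ell'$ and is not in $T_{\ell'}$, so $\xi_x\le\ell'-1\le\sigma(z)-2$. Thus $x$ receives the type $\xi_x$, whether $z$ has its true type or the type $\infty$.
\end{proof}

A \emph{segment} is a sequence $x_1,\dots,x_k$ of non-root nodes of $T_\ell$ in which each node is the parent of the next. It is \emph{lucky} if $\xi_{x_j}\ge\ell'-j$ for all $j$.

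\begin{claim}\label{cl:lucky}
If $w$ is live, then it is at least $k$ steps below its anchor $z$, and the first $k$ nodes after $z$ on the path to $w$ form a lucky segment.
\end{claim}
\begin{proof}
Let $z=x_0,x_1,\dots,x_h=w$ be the path. There are two types for $z$, both at least $\ell'$, that lead to different answers at $w$. The two resulting type sequences differ at every $x_j$, because once they agree they agree from then on.

We show by induction that both types of $x_j$ are at least $\ell'-j$, and that $\xi_{x_j}\ge\ell'-j$ for $j\ge1$. Suppose both types of $x_{j-1}$ are at least $\ell'-j+1$. If $\xi_{x_j}\le\ell'-j-1$, then the first case of \eqref{eq:rule} applies in both sequences and they agree at $x_j$, a contradiction. So $\xi_{x_j}\ge\ell'-j$, and \eqref{eq:min} completes the step.

Suppose $h<k$. Then $w$ has depth less than $(L-\ell')+k=L-\ell$, so its probe asks whether its type is $\ell$. Both of its types are at least $\ell'-h>\ell$, so both answers are no. This is a contradiction, and hence $h\ge k$.
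\end{proof}

\begin{lemma}\label{lem:project}
Let $g$ be a function of $\ell$-vectors that is determined by $\cI_\ell$ and depends on at most $K$ coordinates. For every $j\ge1$, conditioned on $\cI_\ell$, the function $g\circ\Phi_\ell$ depends on $j$ or more coordinates with probability at most $K^{-j}$.
\end{lemma}
\begin{proof}
Let $Q\subseteq T_\ell$ be the set of coordinates on which $g$ depends. The function $g\circ\Phi_\ell$ depends only on the anchors of live nodes of $Q$. Suppose there are $j$ distinct such anchors. Claim~\ref{cl:lucky} gives a lucky segment for each of them, lying on the path from a root to a node of $Q$. All nodes of such a segment are outside $T_{\ell'}$ and have the same anchor. Hence the $j$ segments are pairwise disjoint.

At most $KL$ segments lie on paths from a root to a node of $Q$, and this collection is determined by $\cI_\ell$. By \eqref{eq:cond} and \eqref{eq:params}, a fixed segment is lucky with probability at most
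\[
\prod_{i=0}^{k-1}B^{-i/2}=B^{-k(k-1)/4}\le S^{-9},
\]
and disjoint segments are lucky independently. As $L\le S$, a union bound gives $(KL\,S^{-9})^j\le K^{-j}$.
\end{proof}

\subsection{Communicate + Project}
We now alternate projections with rounds of the algorithm. First we bound the effect of one round.

\begin{lemma}\label{lem:round}
Fix the seed and a family of input graphs indexed by the $\ell$-vectors $y$. Suppose that after $i$ rounds each machine's state depends on at most $r$ coordinates of $y$, and that at most $P$ states depend on $y$ at all. Then at least one of the following holds.
\begin{enumerate}
\item After $i+1$ rounds, each state depends on at most $K$ coordinates, and at most $KP$ states depend on $y$ at all.
\item For a uniformly random $\ell$-vector $y$, the run overflows with probability at least $q^{-r}/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{possible sender} of a machine $p$ is a machine that sends to $p$ in round $i+1$ for at least one $y$. Its state depends on at most $r$ coordinates, so for a uniform $y$ it sends to $p$ with probability at least $q^{-r}$.

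Suppose some $p$ has more than $2Sq^r$ possible senders. The fraction of them that send to $p$ has expectation at least $q^{-r}$. This fraction is at most $q^{-r}/2$ unless the run overflows, and it is always at most $1$. So the second alternative holds.

Otherwise, the new state of each machine is determined by its own old state and the old states of at most $2Sq^r$ others. By \eqref{eq:params}, it depends on at most $K$ coordinates. It is constant unless one of these old states depends on $y$. A machine whose old state depends on $y$ has at most $q^r$ possible states, so it is a possible sender of at most $Sq^r$ machines. Thus at most $(1+Sq^r)P\le KP$ new states depend on $y$.
\end{proof}

\begin{lemma}\label{lem:blind}
Suppose the algorithm has $R$ rounds, where $(R+1)k\le L$. Let $u\ne v$, and consider an event determined by the seed and the final state of the home of $u$. Its probabilities under the four distributions $\cG_{uv}(a,b)$ with $a,b\in\{L,\infty\}$ differ by at most $5/d$.
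\end{lemma}
\begin{proof}
Run the planted experiment with the same randomness and the same seed for all four pairs $(a,b)$. We show that, except with probability $3/d$, either the experiment fails or the home of $u$ ends in the same state in all four runs. Applying Lemma~\ref{lem:tv} twice then gives the result. All bad events below are understood to include that the experiment does not fail.

For $0\le i\le R+1$ and an $(ik)$-vector $y$, let
\[
G_i(y)=G\bigl(\Phi_0\circ\Phi_k\circ\dots\circ\Phi_{(i-1)k}(y)\bigr),
\]
with $G_0(y)=G(y)$. The family $G_i$ is determined by $\cI_{ik}$ and does not involve the seed. By Claim~\ref{cl:input}, all its graphs have maximum degree at most $d$.

For $i\le R$, call stage $i$ \emph{good} if, after $i$ rounds on $G_i(y)$, each state depends on at most $K$ coordinates of $y$, and at most $K^{L+i}$ states depend on $y$ at all. This event is determined by $\cI_{ik}$. Stage $0$ is good by Claim~\ref{cl:input}, because $S(d+1)(L+1)\le K$ and $(d+1)M\le K^L$.

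Suppose stage $i<R$ is good. Apply Lemma~\ref{lem:project} with $j=r$ to each non-constant state. Except with probability $K^{L+i}K^{-3L}\le K^{-L}$, every state after $i$ rounds on $G_{i+1}(y)$ depends on at most $r$ coordinates. Constant states stay constant. So Lemma~\ref{lem:round} applies to the family $G_{i+1}$ with $P=K^{L+i}$, and its first alternative says that stage $i+1$ is good.

Let $\mathcal E$ be the event that the second alternative holds for $G_{i+1}$. Choose $y$ uniformly. The graph $G_{i+1}(y)$ is a legal input that is independent of the seed, so the run on it overflows with probability at most $N^{-1/2}$. On the other hand, it overflows with probability at least $\Pr[\mathcal E]\,q^{-r}/2$. Hence $\Pr[\mathcal E]\le2q^rN^{-1/2}$.

It follows that stage $R$ is good except with probability $R\,(K^{-L}+2q^rN^{-1/2})\le2/d$. If it is good, apply Lemma~\ref{lem:project} once more, with $j=1$, to the final state of the home of $u$. Except with probability $1/K\le1/d$, this state is the same on all graphs $G_{R+1}(y)$. The family $G_{R+1}$ does not involve $(a,b)$. By Claim~\ref{cl:true}, it contains the planted graph for each of the four pairs.
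\end{proof}

\section{Lower Bounds for Cover, Matching, and Independent Set}
In the next two lemmas, let $A\ge2$, $B\ge1000AL$, $S\ge d$ and $\eps=5/d$. We consider $S$-limited algorithms for $N$-vertex graphs of maximum degree at most $d$, with $R$ rounds, where $(R+1)k\le L$. We write $\Pr_{uv}^{a,b}$ for probability over $\cG_{uv}(a,b)$ and the seed. Sums over $(u,v)$ range over ordered pairs of distinct vertices. Let $h$ be the number of hubs in $\cG$, so $\E h=LN/B$.

\begin{lemma}\label{lem:cover}
No such algorithm finds an $A$-approximate vertex cover with probability at least $3/5$ on every input.
\end{lemma}
\begin{proof}
Suppose one does. Take $\theta=0$, run it on $\cG$, and let $C$ be its output. Let $Z$ be the number of edges between a hub of type $L$ and a free vertex. Among these edges, let $Z_1$ count those whose hub is in $C$, and let $Z_2$ count those whose free endpoint is in $C$.

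Put $p=\pi(L)\pi(\infty)w_L/N=\pi(\infty)B/N$. Then $\E Z=N(N-1)p$ lies between $0.99BN$ and $BN$. By Lemma~\ref{lem:blind},
\begin{equation}\label{eq:cover}
\E[Z_1-Z_2]=p\sum_{(u,v)}\Bigl(\Pr\nolimits_{uv}^{L,\infty}[u\in C]-\Pr\nolimits_{uv}^{\infty,L}[u\in C]\Bigr)\le\eps BN .
\end{equation}

For a free vertex $x$, let $z_x$ be its number of neighbors of type $L$. This is binomial with mean at most $B$, so its second moment is at most $2B^2$. Let $Y=(Ah\sum_{x\text{ free}}z_x^2)^{1/2}$. By Cauchy--Schwarz,
\[
\E Y\le\sqrt{A\cdot(LN/B)\cdot2B^2N}\le0.045\,BN .
\]
Since $\theta=0$, the hubs cover all edges. So when the algorithm succeeds, $|C|\le Ah$, and Cauchy--Schwarz gives $Z_2\le Y$. Success also gives $Z_1+Z_2\ge Z$, and therefore $Z_1-Z_2\ge Z-2Y$. In every case $Z_1-Z_2\ge-Z$.

Condition on the types and on a graph of maximum degree at most $d$. The conditional expectation of $Z_1-Z_2$ is then at least $Z/5-2Y$. The remaining graphs have probability at most $N^{-3}$ and satisfy $Z\le N^2$. Thus
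\[
\E[Z_1-Z_2]\ge0.198\,BN-0.09\,BN-1>0.1\,BN,
\]
which contradicts \eqref{eq:cover}.
\end{proof}

\begin{lemma}\label{lem:matching}
No such algorithm finds an $A$-approximate matching with probability at least $3/5$ on every input.
\end{lemma}
\begin{proof}
Suppose one does. Take $\theta=1$ and run it on $\cG$. A vertex $u$ names at most one neighbor. Conditioning on $\tau(u)=L$ therefore gives
\[
\sum_{v\ne u}\frac{\pi(\infty)\,w_L}{N}\,\Pr\nolimits_{uv}^{L,\infty}[u\text{ names }v]\le1 .
\]
By this inequality and Lemma~\ref{lem:blind}, the expected number of free vertices that name a free neighbor is
\[
\frac{\pi(\infty)}{N}\sum_{(u,v)}\Pr\nolimits_{uv}^{\infty,\infty}[u\text{ names }v]\le\frac{N}{w_L}+\eps N\le\frac{2N}{B}.
\]
At most $h$ output edges touch a hub. So the expected size of the output is at most $(L+2)N/B\le N/(500A)$.

Now consider the subgraph induced by the free vertices. Its isolated edges form a matching, and their expected number is at least
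\[
\binom N2\,\frac{\pi(\infty)}{N}\,\Bigl(1-\frac2N\Bigr)^{N-2}\ge\frac{(N-1)\,\pi(\infty)}{2e^2}\ge\frac N{16}.
\]
Graphs of maximum degree above $d$ contribute less than $1$ to this expectation. So the expected size of the output is at least $\frac{3}{5A}(N/16-1)>N/(30A)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $B=\lceil1000A\log\Delta\rceil$, and let
\[
\mu=\min\Bigl\{\frac{\log\Delta}{\log B},\ \sqrt{\frac{\log n}{\log B}}\Bigr\}.
\]
The minimum in the theorem is $\Theta(\mu/\sqrt{\log_B S})$. If $B>S$, its first term is $O(1)$ and there is nothing to prove. So assume $B\le S$. We may then also assume that $\mu$ exceeds a large constant.

Let $L$ be the largest integer with $2B^{L+2}\le\Delta$ and $B^{12L(L+2)}\le n$. Then $3\le L\le\log\Delta$ and $L=\Omega(\mu)$. In particular $B\ge1000AL$, $2d\le\Delta\le S$ and $N^2\le n$.

Suppose the MPC algorithm has $R$ rounds. By Section~\ref{sec:model}, it gives an $S$-limited algorithm with $R+2$ rounds and success probability at least $3/5$. Restrict it to graphs in which all vertices outside $[N]$ are isolated. Lemma~\ref{lem:cover} or Lemma~\ref{lem:matching} yields $(R+3)k>L$. Since $k\le8\sqrt{\log_BS}$, we get $R=\Omega(\mu/\sqrt{\log_BS})-3$.
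\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mis}]
A maximal matching is $2$-approximate, so that case follows from Theorem~\ref{thm:approx}.

For MIS, choose $B$ and $L$ as in the previous proof, with $A=2$. We turn an $S$-limited MIS algorithm into a $2S$-limited maximal matching algorithm with two more rounds. Let $G$ be a graph on $[N]$ of maximum degree at most $d$. Since $N^2\le n$, we can identify the pairs in $[N]$ with vertices of $[n]$. The line graph of $G$, padded with isolated vertices, is then an $n$-vertex graph of maximum degree at most $2d\le\Delta$.

Add one new machine as the home of each $x\in[N]$. In the first round, for every neighbor $x'$ of $x$, this machine sends the adjacency list of $x$ to the home of the pair $\{x,x'\}$. Each machine of the MIS algorithm receives at most $2S$ messages and can build its input from them. Run the MIS algorithm. In the last round, report each selected pair that is an edge of $G$ to the homes of its two endpoints. A vertex that gets exactly one report names the other endpoint.

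Whenever the MIS is correct, the result is a maximal matching of $G$. Lemma~\ref{lem:matching}, with $2S$ in place of $S$, now gives the bound as before.
\end{proof}

\section{A Nearly Matching Algorithm}\label{sec:upper}
For completeness, we check that the first term of Theorem~\ref{thm:approx} is attained. The algorithm is not new. It is the peeling of Parnas and Ron \cite{PR}, simulated as in \cite{GU,Onak}, with the memory kept as a parameter.

\begin{lemma}
Let $n$ be large, let $A\ge\log^3n$, and let $S$ be at least a large constant times $\Delta$. With $n$ machines, an $A$-approximate vertex cover can be computed with high probability in
\[
O\Bigl(\Bigl(1+\frac{\log\Delta}{\sqrt{\log S\cdot\log A}}\Bigr)\log\log S\Bigr)
\]
MPC rounds.
\end{lemma}
\begin{proof}
Give each vertex its own machine and send it its edges. Let $\alpha=\lfloor A/(16\log n)\rfloor$, $I=\lceil\log_\alpha\Delta\rceil$ and $t_i=\max\{1,\Delta\alpha^{-i}\}$. Let $p_i=\min\{1,C\log n/t_i\}$ for a large constant $C$. In step $i=1,\dots,I$, sample each edge afresh with probability $p_i$. Every remaining vertex with at least $p_it_i$ sampled edges to remaining vertices joins the cover and is removed.

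\medskip\noindent\textbf{Approximation.} With high probability, vertices removed in step $i$ have degree at least $t_i/2$ in the remaining graph, and the other vertices have degree less than $2t_i$. So the maximum degree at the start of step $i$ is at most $2\alpha t_i$, and at most $2\alpha t_i\cdot\mathrm{OPT}$ edges remain. Hence the step removes at most $8\alpha\cdot\mathrm{OPT}$ vertices. The total is at most $8\alpha I\cdot\mathrm{OPT}\le A\cdot\mathrm{OPT}$. No edge survives step $I$, since $t_I=p_I=1$.

\medskip\noindent\textbf{Round Complexity.} If $S<\alpha^{15}$, run each step directly in $O(1)$ rounds. Otherwise, let $j$ be the largest power of two with $\alpha^{15j^2}\le S$, and run the steps in batches of $j$. At the start of a batch, draw all its samples and discard those that touch removed vertices. By the degree bound above, the sampled edges form a graph of maximum degree at most $\alpha^{j+2}$ with high probability. Its $j$-hop neighborhoods have at most $\alpha^{7j^2}$ edges. They can therefore be collected in $O(1+\log j)$ rounds of graph exponentiation, with $O(\alpha^{14j^2})$ words per machine. Each vertex then simulates the batch on its own and informs its neighbors of the result. There are $\lceil I/j\rceil$ batches. Since $\log\alpha=\Theta(\log A)$, the bound follows in both cases.
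\end{proof}

\end{document}
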